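\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\zs}{\mathbb Z}
\newcommand{\cs}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\dv}{\,d^*v}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\cqfd}{\hfill$\blacksquare$\medbreak}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\title{The growth series of Thompson's group $F$\\ is hypertranscendental}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the series that counts the elements of Thompson's group $F$ by their
length in the two standard generators. We prove that it satisfies no algebraic
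differential equation, even if the coefficients are allowed to be arbitrary
meromorphic functions in the disk $|z|<1/2$. In particular, it is not rational,
algebraic or D-finite. We encode the elements of $F$ by walks in a quadrant, solve
the resulting equations by the kernel method, and follow the poles that these
equations propagate to the other branches of the series.
\end{abstract}

\section{Introduction}

The \emph{growth series} of a finitely generated group is
$\Gamma(z)=\sum_n\gamma_nz^n$, where $\gamma_n$ is the number of elements of word
length $n$. Its nature has been studied for many families of groups. It is
rational for cocompact hyperbolic groups~\cite{cannon} and for virtually abelian
groups~\cite{benson}. It is algebraic but irrational for certain wreath
products~\cite{parry}, and it can be transcendental for nilpotent
groups~\cite{stoll}.

A well-known unsettled case is Thompson's group~\cite{cfp},
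$$F=\langle x_0,x_1\mid [x_0x_1^{-1},x_0^{-1}x_1x_0],\
[x_0x_1^{-1},x_0^{-2}x_1x_0^2]\rangle ,$$
whose growth series for the generators $x_0,x_1$ begins
$$\Gamma(z)=1+4z+12z^2+36z^3+108z^4+314z^5+906z^6+\cdots .$$
Word length in $F$ is well understood, thanks to Fordham~\cite{fordham} and to Belk
and Brown~\cite{bb}. The positive elements have a rational
series~\cite{burillo,bb}, and Guba proved that the growth rate of $F$ is at least
$(3+\sqrt5)/2$~\cite{guba}. Whether $\Gamma$ is rational, or algebraic, is recorded
as an open question in~\cite{bcw,matucci}. The work closest to ours is that of
Elder, Fusy and Rechnitzer~\cite{efr}. They computed $1500$ coefficients with a
polynomial time algorithm, and found no small algebraic or linear differential
equation that fits them. We know of no published result that excludes even
rationality.

We prove here that $\Gamma$ satisfies no polynomial differential equation at all,
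linear or not. Our starting point is the argument by which Bousquet-M\'elou and
Petkov\v sek~\cite{bmp} showed that knight walks in a quadrant are not D-finite.
(A resemblance between the two problems was noticed in~\cite{efr}.) They cancel
the kernel of a functional equation, obtain relations $G(x)+G(\xi(x))=A(x)$, and
use these to carry a singularity of $G$ to infinitely many places. In
Section~\ref{sec-walks} we describe $F$ by quadrant walks, and a relation of
exactly this form appears in Section~\ref{sec-main}.

Two difficulties remain. The singularities obtained in this way concern an
auxiliary variable, and not $z$. Moreover, a solution of a non-linear equation may
well have infinitely many singularities. We meet the first difficulty with loops in
the $z$-plane that translate the auxiliary variable, and the second by showing that
the poles are too dense. This proves that two ingredients of our formula for
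$\Gamma$ are hypertranscendental. A last family of poles shows that these
ingredients cannot cancel out.

Several of our tools come from the literature on quadrant walks. The elliptic
parametrization of the kernel is that of Fayolle, Iasnogorodski and
Malyshev~\cite{fim}, and Kurkova and Raschel used it to produce infinitely many
poles~\cite{kr}. The reduction of hypertranscendence to a telescoping problem goes
back to H\"older and Ostrowski. It was made systematic by Hardouin and
Singer~\cite{hs}, and applied to walks in~\cite{dhrs,dh}. In these applications the
series keeps a free auxiliary variable, whereas $\Gamma$ has none.

\bigskip

We end this introduction by fixing some terminology. Let $\KK_0\subset\KK$ be
fields of meromorphic functions, stable under differentiation. An element $f$ of
$\KK$ is \emph{D-algebraic} over $\KK_0$ if $P(f,f',\ldots,f^{(n)})=0$ for some
non-zero polynomial $P$ with coefficients in $\KK_0$. Equivalently, $f$ and its
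derivatives generate an extension of finite transcendence degree. Otherwise $f$ is
\emph{hypertranscendental} over $\KK_0$. The D-algebraic elements form a
differential field, which contains every element of $\KK$ that is D-algebraic over
it. Rational, algebraic and D-finite series are D-algebraic over $\cs(z)$. We write
$d^*v=dv/(2i\pi v)$, and $\oint$ denotes integration on the unit circle unless
another circle is specified. A function $f$ on $\cs^*$ is \emph{$q$-periodic} if
$f(qu)=f(u)$.

\section{From forest diagrams to walks in a quadrant}\label{sec-walks}

A \emph{forest diagram} consists of two non-empty sequences of binary trees with
the same total number of leaves. The leaves are aligned in columns, and one tree of
each forest is pointed. Two conditions are imposed:
\begin{itemize}
\item[(i)] no two consecutive leaves are siblings in both forests;
\item[(ii)] neither the first nor the last column consists of two unpointed
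one-leaf trees.
\end{itemize}
Each gap between consecutive columns receives one label from each forest. A gap
inside a tree is labelled $\sf N$ if the next leaf is a left child, and $\sf I$
otherwise. A gap between two trees is labelled $\sf L$ if it lies to the left of
the pointed tree. If it lies to the right, it is labelled $\sf X$ when the next
leaf is a left child, and $\sf R$ otherwise. We use the length formula of Belk and
Brown in the form given in~\cite[Section~2.3]{efr}.

\begin{Theorem}[\cite{bb}]\label{thm-bb}
The elements of $F$ are in bijection with forest diagrams. The length of an element
is the sum, over the gaps of its diagram, of the following weights:
$$\begin{array}{c|ccccc}
 &\sf I&\sf N&\sf L&\sf R&\sf X\\ \hline
\sf I&2&4&2&1&3\\ \sf N&4&4&2&3&3\\ \sf L&2&2&2&1&1\\
\sf R&1&3&1&2&2\\ \sf X&3&3&1&2&2
\end{array}$$
\end{Theorem}

As in~\cite{efr}, we read diagrams column by column with two counters, but our
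counters are different. Throughout the paper,
$$s=z^2,\qquad c=s(1-s),\qquad X=1-1/x,\qquad Y=1-1/y .$$
It will be useful to have an extra parameter $\beta$, whose true value is $z$.

\begin{Proposition}\label{prop-eq}
For $z>0$ small and $|\beta|>z/2$, there are series $Q_{LL},Q_{RL},Q_{RR}$ in $x$
and $y$, convergent for $|x|,|y|\le4$ and analytic in $\beta$, such that
\begin{equation}\label{eq-main}
(XY-c-csxy)\,Q_{ab}(x,y)+B_a(X,Y)Q_{ab}(0,y)+B_b(Y,X)Q_{ab}(x,0)
+B_{ab}Q_{ab}(0,0)=S_{ab}.
\end{equation}
Here $B_L(X,Y)=(s-X)Y+c$, $B_R(X,Y)=(\beta-X)Y$, and
$$\begin{array}{ll}
B_{LL}=(s-X)(s-Y),& S_{LL}=1,\\[2pt]
B_{RL}=(\beta-X)(s-Y),& S_{RL}=sYQ_{LL}(0,y)+s(1-Y)Q_{LL}(0,0)-1,\\[2pt]
B_{RR}=(\beta-X)(\beta-Y)+c,\quad& S_{RR}=S(x)+S(y)+1-sQ_{LL}(0,0),
\end{array}$$
with $S(x)=sXQ_{RL}(x,0)+s(\beta-X)Q_{RL}(0,0)$. The series $Q_{LL}$ is symmetric
in $x$ and $y$. When $\beta=z$, we have $\Gamma(z)=(1-s)^2Q_{RR}(0,0)$.
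\end{Proposition}

\pf We first drop condition (ii). Each added column costs a factor $s$, so this
divides $\Gamma$ by $(1-s)^2$. We also add a gap at each end, the first of weight
$s$ and the last of weight $1$.

The \emph{height} of a gap in a forest is the number of inner nodes whose left
subtree lies entirely to the left of the gap, while the right subtree does not. It
vanishes exactly outside the trees. Crossing a left child is a \emph{rise}
$h\to h+1$. Crossing any other leaf leads from $h$ to some $h'\in[0,h]$, and $h'$
records which nodes are completed and whether the tree ends. Forests are thus in
bijection with walks from $0$ to $0$ made of such steps. Let $U$ and $D$ be the
matrices of rises and of non-rises, acting on row vectors, and let $A=U+D$. Note
that $UD=A$.

A diagram is now a walk in the quadrant. We say that a forest is in phase $R$ from
the gap that follows its pointed tree onwards, and in phase $L$ before. Each step
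is given the weight of the gap it starts from. Condition (i) forbids a step
$U\otimes U$ followed by a step $D\otimes D$. Such factors cannot overlap, and
their middle gap has labels $\sf I,I$. By inclusion-exclusion, we may forget (i) if
we add a step $A\otimes A$ whose weight is $-s$ times that of $U\otimes U$. By
Theorem~\ref{thm-bb}, the transfer matrix $T_{ab}$ in phase $(a,b)$ then has the
following rows, with $\beta=z$:
$$\begin{array}{l|l|l}
\hbox{starting point}&\hbox{row of }T_{ab}&\nu\\ \hline
\hbox{no height is zero}&c\,(D\otimes D+sA\otimes A)&1\\
\hbox{one height is zero, in phase }R&(c/\beta)(D\otimes D+sA\otimes A)&\beta\\
\hbox{one height is zero, in phase }L&c\,A\otimes A&s\\
\hbox{origin, phase }LL&c\,A\otimes A&s\\
\hbox{origin, phase }RL\hbox{ or }LR&(c/\beta)\,A\otimes A&s\beta\\
\hbox{origin, phase }RR&(cs/\beta^2)\,A\otimes A&\beta^2
\end{array}$$
We take this table as the definition of $T_{ab}$, and of the normalizing factor
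$\nu$, for general $\beta$.

Let $\Psi_{ab}(h,k)$ be the total weight of the walks that start from the origin in
phase $LL$ and end at $(h,k)$ in phase $(a,b)$. Entrywise,
$|T_{ab}|\le4zA\otimes A$. Hence $\sum|\Psi_{ab}(h,k)|4^{h+k}$ converges for small
$z$, uniformly in $\beta$. Let $\delta$ be the indicator of the origin. A forest can
change phase only when a step ends at height $0$. Thus
$\Psi_{LL}(1-T_{LL})=\delta$, and
\begin{align*}
\Psi_{RL}(1-T_{RL})&=(\Psi_{LL}-\delta)|_{h=0},\\
\Psi_{RR}(1-T_{RR})&=\Psi_{RL}|_{k=0}+\Psi_{LR}|_{h=0}-(\Psi_{LL}-\delta)|_{h=k=0}.
\end{align*}
The last term corrects the double count of simultaneous changes. For $\beta=z$ we
have $\Gamma=(1-s)^2\Psi_{RR}(0,0)/s$.

Let $Q_{ab}$ be the generating function of $\Psi_{ab}/\nu$, and let $\pi_0$ be the
projection on height $0$. Put $I_L=1-(1-s)\pi_0$, $I_R=1-(1-\beta)\pi_0$,
$C_L=1-\pi_0$ and $C_R=1$. The table gives
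$$\nu(1-T_{ab})(D^{-1}\otimes D^{-1})=I_aD^{-1}\otimes I_bD^{-1}
-c\,C_a\otimes C_b-cs\,U\otimes U+c\,{\bf 1}_{a=b}\,\pi_0\otimes\pi_0 .$$
On generating functions, $U$, $\pi_0$ and $D^{-1}$ send $f(x)$ to $xf(x)$, $f(0)$
and $Xf(x)+(1-X)f(0)$ respectively. Multiplying the three equations by
$D^{-1}\otimes D^{-1}$ therefore gives~\eqref{eq-main}.\cqfd

\section{The growth series is hypertranscendental}\label{sec-main}

\subsection{The main result}

\begin{Theorem}\label{thm-main}
The growth series of Thompson's group $F$ with respect to $\{x_0,x_1\}$ is
hypertranscendental over the field of meromorphic functions in the disk $|z|<1/2$,
and hence over $\cs(z)$.
\end{Theorem}

Thus even approximations of $\gamma_n$ are out of reach of differential equations:
if $a_n=\gamma_n+O(2^n)$, then $\sum a_nz^n$ is hypertranscendental over $\cs(z)$.
The rest of the paper is devoted to the proof.

\subsection{The roots of the kernel}

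The kernel of~\eqref{eq-main} vanishes on the curve
\begin{equation}\label{curve}
(XY-c)(1-X)(1-Y)=cs,
\end{equation}
which we complete in $\mathbb P^1\times\mathbb P^1$. Its discriminant in $Y$ is
$\Delta(X)=(1-X)d(X)$, where
$$d(X)=(1-X)(X-c)^2-4csX .$$
For $0<z\le1/2$ we have $d(0)>0$, $d(c)<0$ and $d(1)<0$. The value $d(0.6)$
decreases with $z$ and is positive at $z=0.43$. At $z=1/2$ we have
$(1-c)^2/4<4cs$, so that $d<0$ on $[c,1]$. Hence there exists $z_*\in(0.43,0.5)$
such that, for $0<z<z_*$, the polynomial $d$ has three roots
$$0<e_1<c<e_2<e_3<1,$$
and $e_2,e_3$ merge at $z_*$.

For $0<z<z_*$ the curve is smooth, of genus $1$. It has two real ovals, one above
$[e_2,e_3]$ and one above $[1,\infty]\cup[-\infty,e_1]$. The periods of
$dX/\sqrt\Delta$ are generated by $\omega_1\in i\mathbb R_{>0}$ and $\omega_2>0$.
Let $t$ be the integral of this form, starting from the unique point with $X=Y<0$.
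We choose its sign so that $X$ decreases at $t=0$. Let $-\tau$ be the first negative
value of $t$ at which $X=e_1$. Define
$$u=e^{2i\pi t/\omega_1},\quad p=e^{-2i\pi\omega_2/\omega_1},\quad
\kappa=e^{-2i\pi\tau/\omega_1},\quad q=\kappa^4,\quad
\rho=\frac{\log p}{\log q}=\frac{\omega_2}{4\tau}.$$
Then $X$ and $Y$ are $p$-periodic functions of $u\in\cs^*$. The oval above
$[e_2,e_3]$ is $u<0$, and the other one is $u>0$. An involution of an elliptic curve
that has a fixed point is a reflection, so that
$$Y(u)=X(1/u),\qquad X(\xi u)=X(u),\qquad Y(\eta u)=Y(u),$$
where $\xi u=\kappa^2/u$ and $\eta u=\kappa^{-2}/u$. Note that $\xi\eta u=qu$. At the
points $\kappa,-\kappa,-\kappa p^{-1/2},\kappa p^{-1/2}$, the function $X$ takes the
values $e_1,e_2,e_3,1$. Let $w\in(1,\kappa p^{-1/2})$ be the point where $X=\infty$.
Finally, put
$$\ell(X)=1-s-X,\qquad m(X)=X-s-\frac s{1-X},\qquad \mu(X)=\frac X{m(X)} .$$
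The function $m$ has two zeros, $X_1=2s+2s^2+\cdots$ and $X_2=1+s-X_1$. The two
points of the curve with $Y=1-s$ are $(X_1,1-s)$ and $(X_2,1-s)$.

\begin{Lemma}\label{lem-geom}
We have $X(1/w)=0$, $w<1/\kappa$ and $w\in\kappa^3p^{1/2+\zs}$. If $z$ is small, then
$|x|<3$ on the annulus $\kappa^2/w\le|u|\le w$, and there exist $\alpha_0$ and $u_1$
in $(-1,-\kappa)$ such that $X(\alpha_0)=z$ and $X(u_1)=X_1$.
\end{Lemma}

\pf On the curve, $Y=0$ forces $X\in\{1+s,\infty\}$, and $Y=\infty$ forces
$X\in\{0,1\}$. On $[1,w)$ we have $X<0$, and therefore $Y<0$. The two points above
$X=\infty$ have $Y=0$ and $Y=1$. Thus $Y(w)=0$ and $Y(\xi w)=1$. This means that
$X(1/w)=0$ and $w/\kappa^2\in\kappa p^{1/2+\zs}$. As $X\le0$ on $[1/w,1]$, we have
$\kappa<1/w$.

The only poles of $x=1/(1-X)$ are double poles at $\kappa p^{1/2+\zs}$. The
expansion of the Weierstrass function gives
$$x(u)=a-b\sum_{n\ge1}\frac{np^{n/2}}{1-p^n}\big((u/\kappa)^n+(\kappa/u)^n\big),$$
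and $b>0$ because $x$ decreases on $(\kappa,w)$. On our annulus, it follows that
$|x(u)-a|\le a-x(|u|)\le a$. Now $a$ is the mean of $x$ on the circle $|u|=\kappa$,
where $X\in[e_1,e_2]$. For small $z$ we have $d(2c)>0$, so that $e_2<2c$ and
$|x|\le2/(1-2c)<3$.

On $[-1,-\kappa]$, the function $X$ takes all values between $e_2$ and $X(-1)$. The
latter is a positive root of $(X^2-c)(1-X)^2=cs$, and this equation has no root in
$(0,z]$. Hence $e_2<2c<X_1<z<X(-1)$.\cqfd

We shall also need the classical description of the periods near a nodal
fibre~\cite{kodaira}. The functions $\omega_2$ and $\tau$ are integrals on arcs that
stay away from the node, so they are holomorphic and positive at $z_*$. For some
integer $n_*\ge1$,
\begin{equation}\label{node}
\frac{\omega_1}{\omega_2}=\frac{n_*}{2i\pi}\log(z_*-z)
+\hbox{a function holomorphic at }z_* .
\end{equation}

\begin{Lemma}\label{lem-rho}
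The function $\rho(z)$ is not constant.
\end{Lemma}

\pf The translation $t\mapsto t-2\tau$ is the map $\varphi(X,Y)=(Y,1+c/Y-X)$. As
$\varphi$ is rational in $s$, continuation along a loop changes $2\tau$ by a period.
By~\eqref{node} the modulus of the curve is not constant. The monodromy group of the
periods thus has finite index in $SL_2(\zs)$, and some loop changes $\omega_2$ by a
non-zero period $\omega$. If $\rho$ is constant, then $\omega/(2\rho)$ is a period,
and $\rho$ is rational. Some iterate $\varphi^n$ is then the identity on the
irreducible surface defined by~\eqref{curve} in the variables $s,X,Y$.

Take $X=Y=1-v$ and $s=v^3/(1-2v)$, where
$$v^6+10v^4-21v^3+18v^2-7v+1=0 .$$
Then $c=X(2X-1)$, and this point lies on the curve and is fixed by $\varphi$. The
squares of the six roots sum to $-20$, so we can choose $v$ non-real. The Jacobian
matrix of $\varphi$ at this point has determinant $1$ and non-real trace $1/X-2$.
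Its eigenvalues are not roots of unity. The point is therefore an isolated fixed
point of $\varphi^n$ in the $(X,Y)$-plane, a contradiction.\cqfd

\subsection{The kernel method}

In this subsection, $z$ is small and positive. Let $\zeta=u\vartheta'/\vartheta$,
where $\vartheta(u)=\sum_{n\in\zs}(-1)^nq^{(n+1/2)^2/2}u^{n+1/2}$. The form
$\zeta(u)du/u$ has simple poles of residue $1$ at $q^\zs$. Moreover
$\zeta(qu)=\zeta(u)-1$ and $\zeta(1/u)=-\zeta(u)$. Define
\begin{gather*}
E(v,u)=\zeta(v/u)+\zeta(vu/\kappa^2),\\
\hat E(v,u)=E(v,u)-E(v,u_1),\qquad \Omega(v)=E(v,1/w)-E(v,w).
\end{gather*}
As a function of $u$, $E(v,u)$ is invariant under $\xi$ and $\eta$. As a function of
$v$, any difference $E(v,u)-E(v,u')$ changes sign under $\xi$ and $\eta$, and so is
$q$-periodic. One also checks that
$$\Omega(1/v)=\Omega(v)=-\Omega(v/\kappa^2).$$
Modulo $q^\zs$, the function $\Omega$ has four simple poles. Its four zeros are then
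the fixed points $\pm\kappa^{\pm1}$ of $\xi$ and $\eta$. In particular
$\Omega(1)\ne0$.

Let $\cA$ be the annulus $\kappa^2\le|u|\le1$, and $\tilde\cA$ the annulus
$1\le|u|\le\kappa^{-2}$.

\begin{Lemma}\label{lem-cauchy}
A function $R$ that is holomorphic near the unit circle can be written
$R=f+\tilde f$, where $f$ is holomorphic and $\xi$-invariant on $\cA$, and
$\tilde f$ is holomorphic and $\eta$-invariant on $\tilde\cA$. Let $\hat f=f$ inside
$\cA$ and $\hat f=-\tilde f$ inside $\tilde\cA$. Then
\begin{equation}\label{cauchy}
\oint R(v)\big(E(v,u)-E(v,u')\big)\dv=\hat f(u)-\hat f(u'),
\end{equation}
so that $f$ is unique up to an additive constant. If $R$ is meromorphic on $\cs^*$,
so is $f$, and
\begin{equation}\label{propagate}
f(qu)=f(u)+R(\eta u)-R(u).
\end{equation}
\end{Lemma}

\pf Up to constants, we look for $f$ in the form
$\sum_{n\ge1}f_n(u^n+\kappa^{2n}u^{-n})$ and for $\tilde f$ in the form
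$\sum_{n\ge1}\tilde f_n(u^{-n}+\kappa^{2n}u^n)$. For each $n$ we get a linear system
of determinant $1-q^n$. This proves existence.

Replace $R$ by $f$ in the integral~\eqref{cauchy}. The integrals on the two boundary
circles of $\cA$ are opposite, so the one on the unit circle is half the sum of the
residues in $\cA$. The same argument applies to $\tilde f$ on $\tilde\cA$, with the
opposite sign. This gives~\eqref{cauchy}.

Finally, $f=R-\tilde f$ extends $f$ to $\cA\cup\tilde\cA$. The identity
$f(qu)=f(\eta u)=R(\eta u)-\tilde f(u)$ extends it to $\cs^*$.\cqfd

We apply this to $R=\ell(X)\ell(Y)$, which is invariant under $u\mapsto1/u$. We
obtain a unique function $G$, holomorphic on $\cA$, such that
\begin{equation}\label{eq-G}
G(\xi u)=G(u),\qquad G(u)+G(1/u)=\ell(X)\ell(Y).
\end{equation}
This is our counterpart of the knight equation of~\cite{bmp}. Let
$$\lambda=\frac{s^2}{s^2-G(u_1)},\qquad
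H(u)=s+\lambda\left(\frac{\mu(Y(u))}{1-s}\big(G(1/u)-G(u_1)\big)-1+Y(u)\right).$$
For $\alpha$ and $\alpha'$ near the interval $(-w,-1)$, let
\begin{align*}
V(u;\alpha)&=\oint\frac{H(v)\hat E(v,u)}{X(\alpha)-X(v)}\dv,&
\Theta(u;\alpha)&=\mu(X(u))V(u;\alpha)-V(w;\alpha),\\
J(\alpha,\alpha')&=\oint\frac{\Omega(v)\Theta(v;\alpha)}{X(\alpha')-Y(v)}\dv,&
g(\alpha,\alpha')&=\oint\frac{\Omega(v)\dv}{(X(\alpha)-X(v))(X(\alpha')-Y(v))}.
\end{align*}
The first integral defines $V$ for $u$ inside $\cA$, and Lemma~\ref{lem-cauchy}
continues it to $\cs^*$.

\begin{Proposition}\label{prop-sol}
If $\alpha\in(-w,-1)$ and $\beta=X(\alpha)$, then
\begin{equation}\label{solution}
(1-s)\,Q_{RR}(0,0)\,\big(1+c\,g(\alpha,\alpha)\big)
=2J(\alpha,\alpha)+(\lambda-s)\,g(\alpha,\alpha).
\end{equation}
\end{Proposition}

\pf We have $\beta>z$, and $X\ne\beta$ on $\cA$. By Lemma~\ref{lem-geom} we may
substitute $x(u),y(u)$ in~\eqref{eq-main} for $u$ near the unit circle. The kernel
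then vanishes. The following identities hold on the curve:
\begin{align}
\ell(X)B_L(X,Y)&=c\,m(Y),\label{id1}\\
\ell(X)\ell(Y)(B_{LL}-c)&=-c\big((1-X)m(X)+(1-Y)m(Y)+2s^2\big).\nonumber
\end{align}

\emph{Phase $LL$.} Put $\lambda'=1-cQ_{LL}(0,0)$ and multiply~\eqref{eq-main} by
$\ell(X)\ell(Y)$. We obtain $f(u)+f(1/u)=\lambda'\ell(X)\ell(Y)$, with
$$f=c\,m(X)\big(\ell(X)Q_{LL}(x,0)-(1-X)Q_{LL}(0,0)\big)-cs^2Q_{LL}(0,0).$$
Thus $f=\lambda'G$. At $u_1$ this reads $\lambda'G(u_1)=s^2(\lambda'-1)$. Hence
$G(u_1)\ne s^2$ and $\lambda'=\lambda$. Solving for $Q_{LL}(0,y)$ now gives
$\ell(Y)S_{RL}=H$.

\emph{Phase $RL$.} Multiplying~\eqref{eq-main} by $\ell(Y)/(\beta-X)$ gives
$$\frac{c\,m(X)Q_{RL}(x,0)}{\beta-X}
+\ell(Y)\big(YQ_{RL}(0,y)+(s-Y)Q_{RL}(0,0)\big)=\frac H{\beta-X}.$$
The first term vanishes at $u_1$, so it equals $V$ by Lemma~\ref{lem-cauchy}. In
particular $V(w;\alpha)=-cQ_{RL}(0,0)$, and $S(x)=(\beta-X)\Theta/(1-s)$.

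\emph{Phase $RR$.} Since $1-sQ_{LL}(0,0)=(\lambda-s)/(1-s)$, we have
$$\frac{XQ_{RR}(x,0)}{\beta-X}+\frac{YQ_{RR}(0,y)}{\beta-Y}+Q_{RR}(0,0)
=\frac{S(x)+S(y)+\frac{\lambda-s}{1-s}-cQ_{RR}(0,0)}{(\beta-X)(\beta-Y)}.$$
We integrate this against $\Omega$. As $X(1/w)=Y(w)=0$, the left-hand side gives
$Q_{RR}(0,0)$ by~\eqref{cauchy}. As $\Omega(1/v)=\Omega(v)$, each of $S(x)$ and
$S(y)$ contributes $J/(1-s)$.\cqfd

We record a second expression of $J$. The function $H/(X(\alpha)-X)$ vanishes at
$w$. By Lemma~\ref{lem-cauchy}, the integral that defines $V(u;\alpha)$ is therefore
also valid at $u=w$. Exchanging the two integrations, we find
\begin{align}
J(\alpha,\alpha')&=\oint\frac{H(u)W(u;\alpha')}{X(\alpha)-X(u)}\,d^*u,\label{dual}\\
W(u;\alpha')&=\oint_{|v|=1-\varepsilon}\Omega(v)\,
\frac{\mu(X(v))\hat E(u,v)-\hat E(u,w)}{X(\alpha')-Y(v)}\dv .\nonumber
\end{align}
Finally, let $Z(u;\alpha)$ be defined like $V(u;\alpha)$, with $H$ replaced by
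$\mu(Y)$.

\subsection{The other branches of the growth series}

We fix a small $z_0>0$ and a small disk $\cU$ centred at $z_0$. All the above
quantities depend analytically on $z\in\cU$. A \emph{good domain} is a simply
connected Riemann surface, spread over the disk $|z|<1/2$ and containing $\cU$, on
which the curve is smooth, its parametrization continues holomorphically, and
$|p|,|\kappa|<1$.

\begin{Lemma}\label{lem-loops}
There exist a good domain $\cZ_R$, on which $u_1$ is holomorphic, and a loop
$\Lambda_R$ in $\cZ_R$, based at $z_0$, along which $\alpha_0$ is continued into
$\alpha_0p^N$ for some $N\ge1$. There are also a good domain $\cZ_L$ and a loop
$\Lambda_L$ with the same properties, the roles of $\alpha_0$ and $u_1$ being
exchanged.
\end{Lemma}

\pf One of the points $u_1$, $\xi u_1$ has $Y=1-s$. So in both cases it is enough to
follow a point $v(z)<0$ such that $X(v)=\beta(z)$, where $\beta(z)$ is $z$ or $1-s$.
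We have
\begin{align*}
d(z)&=z^2(1-z)(1-2z+z^2-2z^3-6z^4+z^6),\\
d(1-s)&=s(1-s)^2(1-6s+s^2).
\end{align*}
Each of these has a single zero in $(0,1/2]$, and this zero is simple. They are
$z_R\in(0.42,0.43)$ and $z_L=\sqrt2-1$. Thus $z_L<z_R<z_*$.

Consider the path that follows the real axis from $z_0$ to a point close to $z_*$,
passing just above $z_L$ and $z_R$, then turns once around $z_*$, and comes back by
the same route. By~\eqref{node} it preserves $\omega_2$ and $\tau$, and changes
$\omega_1$ into $\omega_1+n_*\omega_2$. The inequalities $|p|,|\kappa|<1$ say that
$\omega_1/\omega_2$ and $\omega_1/\tau$ have positive imaginary parts. They hold on
the real axis, before and after the turn. They also hold on a small circle around
$z_*$, because there $\omega_1/\omega_2$ has a large imaginary part and a bounded
real part. A thin simply connected surface spread along this path is therefore a good
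domain. We enlarge it so that it contains the zero $z_\beta$ of $d(\beta(z))$ at both
passages, but not the other of the points $z_L,z_R$.

Write $v=\kappa e^{2i\pi a/\omega_1}$, where $a=\int_{e_1}^{\beta}dX/\sqrt\Delta$. On
our domain, $a$ branches only at the two copies of $z_\beta$. At the first one,
$\beta$ equals $e_2$ or $e_3$. The local monodromy there is
$$a\mapsto j\omega_1+j'\omega_2-a,\qquad\hbox{with $j$ odd.}$$
Near $z_*$, the point $\beta(z)$ stays away from the roots of $\Delta$. Hence
$a-k\omega_1$ is holomorphic at $z_*$ for some integer $k$, and the turn adds
$kn_*\omega_2$ to $a$. In terms of the continued periods, the monodromy at the second
copy of $z_\beta$ is thus
$$a\mapsto j\omega_1+\big(j'+(2k-j)n_*\big)\omega_2-a .$$
The product of these two reflections translates $a$ by $\pm(2k-j)n_*\omega_2$, which
is not zero. We take the corresponding loop, suitably oriented.\cqfd

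We call \emph{monomials} the functions $\pm\alpha_0^iu_1^j\kappa^kp^{l/2}$ on $\cU$,
with integer exponents. By Lemmas~\ref{lem-loops} and~\ref{lem-rho},
\begin{equation}\label{indep}
\hbox{a monomial is constant only if its four exponents vanish.}
\end{equation}

To continue our integrals we use a standard principle (compare~\cite[Section~10]{rains}).
Let $\cT$ be a connected complex manifold on which $p,\kappa$ are holomorphic, with
$0<|p|,|\kappa|<1$. A meromorphic function $f(t,v)$ on $\cT\times\cs^*$ is
\emph{conical} if each component of its polar set is either vertical, that is, of the
form $\cT'\times\cs^*$, or a graph
$$v=b(t)\,(p^j\kappa^k)^{\pm1},\qquad j,k\ge0,$$
where $b$ belongs to a finite set of holomorphic maps $\cT\to\cs^*$.

\begin{Lemma}\label{lem-cont}
Let $f$ be conical, and holomorphic near $\{t_0\}\times C$, where $C$ is a circle
centred at $0$. Call a polar graph \emph{inner} or \emph{outer} according to its
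position relative to $C$ at $t_0$. Then $\oint_Cf\dv$ extends meromorphically to
$\cT$. Its poles come from the vertical components, or from the meeting of an inner
graph with an outer one.
\end{Lemma}

\pf Near any $t_1\in\cT$, choose a circle that meets no polar graph. Only finitely
many inner graphs lie outside it, and only finitely many outer graphs lie inside. To
the integral on this circle, add the residues of $f\,dv/v$ along the former, and
subtract those along the latter. The result is meromorphic in $t$ and does not depend
on the circle, so these local definitions glue. When graphs of one kind only meet,
the sum of their residues is an integral on a small circle, and no pole is
created.\cqfd

Take for $\cT$ the product of a good domain by copies of $\cs^*$, one for each of the
variables $u,\alpha,\alpha'$ that is present. In the integrals for $G,V,Z$ and $W$,
we treat the two terms of $E$ separately. The graphs that depend on $u$ are
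$v\in uq^\zs$ or $v\in(\xi u)q^\zs$. They are inner for large exponents and outer for
very negative ones. When one of them meets a graph of the opposite kind, $u$ therefore
lies on a graph of the conical form. (The additive constant in $G$ is fixed
by~\eqref{eq-G} at $u=1$.) We can thus apply Lemma~\ref{lem-cont} repeatedly, ending
with~\eqref{dual}. We conclude that $G$ and $g$ are meromorphic above $\cZ_L$ and
$\cZ_R$, and that $\lambda,H,V,Z,W,J$ are meromorphic above $\cZ_R$.

The lemma also locates the poles in $u$. Modulo $p^\zs q^\zs$, they are among
\begin{equation}\label{poles}
\begin{array}{ll}
w^{\pm1}&\hbox{for }G,\\
w^{\pm1},\ u_1^{\pm1},\ \kappa^2u_1^{\pm1}&\hbox{for }H,\\
\hbox{those of }H,\hbox{ and }\alpha,\ \kappa^2/\alpha&\hbox{for }V\hbox{ and }Z,\\
\hbox{those of }H,\hbox{ and }1/\alpha',\ \alpha'/\kappa^2\quad&\hbox{for }W.
\end{array}
\end{equation}
Put $\alpha_n=\alpha_0p^n$. By~\eqref{indep}, the points listed in~\eqref{poles}
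remain distinct modulo $p^\zs q^\zs$, as functions of $z$, when $\alpha$ and $\alpha'$
are taken among the $\alpha_n$. All the specializations made below are therefore
meromorphic functions on $\cU$.

Write $J_M=J(\alpha_M,\alpha_M)$ and $g_M=g(\alpha_M,\alpha_M)$. In~\eqref{solution},
let $\alpha$ slide along the negative axis up to $\alpha_0$, so that $\beta$ decreases
to $z$. Then continue the resulting identity along $\Lambda_R$, several times. For
every multiple $M\ge0$ of $N$, we obtain
\begin{equation}\label{branches}
\Gamma_M\,(1+cg_M)=(1-s)\big(2J_M+(\lambda-s)g_M\big),
\end{equation}
where $\Gamma_M$ is the meromorphic continuation of $\Gamma$ along
$\Lambda_R^{M/N}$. (Should $1+cg_0$ vanish identically, \eqref{branches} would hold
with $\Gamma_M=0$, which would serve our purpose equally well.)

\subsection{The function $G$ has too many poles}

We now let the functional equation create new poles from old ones, as in~\cite{bmp}.

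\begin{Lemma}\label{lem-many}
Let $z\in\cU$ be real, with $\rho(z)$ irrational. There exists $j_0$ such that $G$ has
a pole at $wp^jq^n$ for all $j\ge j_0$ and $n\ge1$.
\end{Lemma}

\pf Let $R=\ell(X)\ell(Y)$ and $u=wp^jq^n$. Choose $k$ such that
$uq^{-k}\in(q,1]$. By~\eqref{propagate}, for $v$ near $u$,
$$G(v)=G(vq^{-k})+\sum_{i=1}^k\big(R(\eta(vq^{-i}))-R(vq^{-i})\big).$$
The point $uq^{-k}$ depends only on $j$, and distinct values of $j$ give distinct
points. So it is not a pole of $G$ if $j$ is large.

In the set $wp^\zs q^\zs$, the poles of $R$ are $w$ and $\xi w\equiv w/q$, modulo
$p^\zs$. Let $r_0\ne0$ be the residue of $X\,du/u$ at $w$. Its residue at $\xi w$ is
$-r_0$. Since $Y(w)=0$ and $Y(\xi w)=1$, the residues of $R\,du/u$ at these points are
$-(1-s)r_0$ and $-sr_0$, with sum $-r_0$. The poles of $R\circ\eta$ in the same set are
$w/q^2$ and $w/q$, modulo $p^\zs$, and the corresponding sum is $r_0$. For large $j$,
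the points $uq^{-i}$ include $wp^j$, $wp^j/q$ and $wp^j/q^2$. Hence $G(v)\,dv/v$ has
residue $2r_0$ at $u$.\cqfd

\begin{Proposition}\label{prop-G}
Let $v(z)$ be $\alpha_0$ or $u_1$, and let $N\ge1$. No non-zero differential polynomial
with coefficients meromorphic on $\cU$ annihilates all the functions
$y_M(z)=G(vp^M)$, for $M=0,N,2N,\ldots$
\end{Proposition}

\pf Assume that $P(y_M,y_M',\ldots,y_M^{(n)})=0$ for all these $M$. Choose a real
$z_1\in\cU$ such that $\rho(z_1)$ is irrational, $\rho'(z_1)\ne0$, and the coefficients
of $P$ are finite and not all zero at $z_1$. Since $v(z_1)<0$, the $y_M$ are holomorphic
at $z_1$, by~\eqref{propagate}.

We use the variable $\theta$ defined by $u=q^\theta$. Then $vp^M$ corresponds to
$\theta_M=\theta_0+M\rho$. By~\eqref{propagate}, $G(qu)-G(u)$ is $p$-periodic. Hence
$e(z,\theta)=G(p^Nq^\theta)-G(q^\theta)$ has period $1$ in $\theta$. Let $\MM$ be the
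field of meromorphic functions of $\theta\in\cs$ of period $1$. Differentiating
$y_{M+N}-y_M=e(z,\theta_M(z))$ gives, at $z=z_1$,
$$y^{(i)}_{M+N}-y^{(i)}_M=\epsilon_i(\theta_M,M).$$
Here $\epsilon_i(\theta,T)\in\MM[T]$ has degree at most $i$, and its coefficient of
$T^i$ is $\rho'(z_1)^i\,\partial_\theta^ie$. From now on $z=z_1$.

Let $\sigma$ be the substitution $\theta\mapsto\theta+N\rho$, $T\mapsto T+N$,
$Y_i\mapsto Y_i+\epsilon_i$, acting on $\MM(T)[Y_0,\ldots,Y_n]$. As $\rho$ is real and
irrational, the elements of $\MM$ fixed by $\sigma$ are constant. Moreover, for
$f\in\MM$, the difference $\sigma f-f$ is never a non-zero constant, as one sees by
integrating over a horizontal period. Looking at the two highest coefficients, we
deduce that
\begin{equation}\label{degree}
\deg(\sigma f-f)\ge\deg f-1\qquad\hbox{for }f\in\MM[T]\hbox{ of positive degree.}
\end{equation}
Applied to the monic numerator and denominator of a fraction, this shows that the
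elements of $\MM(T)$ fixed by $\sigma$ are constant.

Let $I$ be the ideal of those elements of $\MM[T][Y_0,\ldots,Y_n]$ that vanish at
$(\theta_M,M,y_M,\ldots,y_M^{(n)})$ for all large multiples $M$ of $N$. It is stable
under $\sigma$ and contains $P$. The $\theta_M$ are dense in a horizontal line modulo
$1$, so $I\cap\MM[T]=\{0\}$. Thus $I$ generates a proper, non-zero, $\sigma$-stable
ideal of $\MM(T)[Y_0,\ldots,Y_n]$.

We now use the classical telescoping argument (see~\cite{hs}). Take a monic element of
this ideal whose leading monomial is minimal for a graded order. By minimality it is
fixed by $\sigma$. So are its partial derivatives in the $Y_i$, and one of them has
degree exactly $1$. Therefore
$$\sum_{i=0}^kc_i\epsilon_i=\sigma f-f,\qquad c_i\in\cs,\quad c_k\ne0,\quad f\in\MM(T).$$
We may replace $f$ by its polynomial part $\sum f_iT^i$. By~\eqref{degree} its degree is
at most $k+1$, and $f_{k+1}$ is constant. The coefficient of $T^k$ gives
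$$c_k\,\rho'(z_1)^k\,\partial_\theta^ke=\sigma f_k-f_k+C,\qquad C\in\cs .$$
In other words, $c_k\rho'(z_1)^k\partial_\theta^kG(q^\theta)-f_k-C\theta/(N\rho)$ has
period $N\rho$. Since $f_k$ has period $1$, the function $G(q^\theta)$ has only $O(L)$
poles in $[0,L]$. But Lemma~\ref{lem-many} provides a number of distinct poles that is
quadratic in $L$.\cqfd

\subsection{A double sum, and its poles}

We still have to separate $G(\alpha_0)$ and $G(u_1)$ from the other integrals hidden
in~\eqref{branches}. We shall not evaluate these integrals. It is enough to know how
they depend on $M$.

Let $\KK$ be the field of meromorphic functions on $\cU$, and let
$\zeta_j=(u\,d/du)^j\zeta$. A monomial is \emph{admissible} if it is not in
$p^\zs\kappa^{2\zs}$. A sequence $(f_M)_{M\ge0}$ in $\KK$ is \emph{tame} if there exist a
finite set $\Xi\subset\KK$ and a finite set $\mathcal B$ of admissible monomials with the
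following property. Each $f_M$ is a linear combination of elements of $\Xi$, whose
coefficients are complex polynomials in the functions
\begin{equation}\label{symbols}
\zeta_j(\alpha_n/b),\qquad j\ge0,\quad 0\le n\le M,\quad b\in\mathcal B,\quad
\alpha_n/b\notin q^\zs .
\end{equation}
Tame sequences form a $\KK$-algebra, which is closed under taking partial sums.

Let
$$r=\frac1{\alpha_0X'(\alpha_0)},\qquad \chi=\mu(Y(\alpha_0))-\mu(Y(\xi\alpha_0)),
\qquad h_n=H(\alpha_n)-H(\xi\alpha_n).$$
By~\eqref{id1}, $1/\mu(Y)=\ell(X)\big((s-X)/c+1/Y\big)$ on the curve. The two points
above $X=z$ are distinct, and so $\chi\ne0$.

\begin{Proposition}\label{prop-tame}
The sequences $g_M$ and
$$J_M-r^2\chi\sum_{n,k=1}^Mh_n\,\Omega(\alpha_k)\,E(\alpha_n,1/\alpha_k)$$
are tame. Moreover, $g_n-g_{n-1}$ is the product of $r\Omega(\alpha_n)$ by an algebraic
function of $z$ that does not depend on $n$.
\end{Proposition}

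\pf Let $f$ be meromorphic on $\cs^*$, with no pole on the unit circle. Consider
$I(\alpha)=\oint f(v)\dv/(X(\alpha)-X(v))$, continued from $(-w,-1)$. The inner poles of
the denominator are $\alpha p^j$ for $j\ge1$ and $(\xi\alpha)p^j$ for $j\ge0$. Replacing
$\alpha$ by $\alpha/p$ preserves the integrand, but makes the point $\alpha$ inner and the
point $\xi\alpha$ outer. Hence
$$I(\alpha)-I(\alpha/p)=\frac{f(\alpha)+f(\xi\alpha)}{\alpha X'(\alpha)} .$$
If the denominator contains $Y(v)$ instead of $X(v)$, the numerator on the right becomes
$f(1/\alpha)+f(\alpha/\kappa^2)$. Applying this rule to both variables of $g$ gives
$$g_n-g_{n-1}=2r\,\Omega(\alpha_n)
\left(\frac1{z-Y(\alpha_0)}-\frac1{z-Y(\xi\alpha_0)}\right).$$
We also apply it to the definition of $J$, to that of $W$, and to~\eqref{dual}. The
resulting identities extend meromorphically in all variables, and they give
\begin{align*}
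J(\alpha_0,\alpha_M)&=J_0+r\sum_{k=1}^M\Omega(\alpha_k)
 \big(\Theta(1/\alpha_k;\alpha_0)-\Theta(\alpha_k/\kappa^2;\alpha_0)\big),\\
W(u;\alpha_M)&=W(u;\alpha_0)+r\chi\sum_{k=1}^M\Omega(\alpha_k)\hat E(u,1/\alpha_k),\\
J_M&=J(\alpha_0,\alpha_M)+r\sum_{n=1}^M\big(H(\alpha_n)W(\alpha_n;\alpha_M)
 +H(\xi\alpha_n)W(\xi\alpha_n;\alpha_M)\big).
\end{align*}
Insert the first two lines in the third, and recall that
$\hat E(\xi u,\cdot)=-\hat E(u,\cdot)$. The announced double sum appears. All the other
terms are built, by products and partial sums, from
\begin{itemize}
\item[---] $\Omega(\alpha_n)$ and $E(\alpha_n,u_1)$, which are tame by definition;
\item[---] the values of $H$ and $W(\cdot\,;\alpha_0)$ at $\alpha_n$ and $\xi\alpha_n$;
\item[---] the values of $V(\cdot\,;\alpha_0)$ at $1/\alpha_n$ and $\alpha_n/\kappa^2$.
\end{itemize}
It remains to prove that these values form tame sequences.

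A $q$-periodic function of $u$ whose poles are admissible monomials is a finite
$\KK$-linear combination of $1$ and of functions $\zeta_j(u/b)$, where $b$ runs over its
poles modulo $q^\zs$. Its values along any of the sequences $\alpha_n$, $\xi\alpha_n$,
$1/\alpha_n$, $\alpha_n/\kappa^2$ are therefore tame, provided the sequence avoids the
poles. In the cases below, both conditions follow from~\eqref{indep} and~\eqref{poles}.

Let $f$ be one of $G$, $Z$ and $W/\Omega$. Then $f(qu)-f(u)$ is $p$-periodic. For $G$ and
$Z$ this is~\eqref{propagate}. The integrand of $W$ is $q$-periodic in $u$, so
$W(qu)-W(u)$ is a finite sum of residues at points $v\in uq^\zs\cup(\xi u)q^\zs$. Each of
them is $\pm\Omega(u)$ times a $p$-periodic function of $u$, as required. It follows that
$f(pu)-f(u)$ is $q$-periodic. Its poles are admissible, since the zeros of $\Omega$ are.
By summation, the values of $G$, $Z$ and $W$ that we need are tame, and hence so are those
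of $H$.

Finally, let $e(u)=G(pu)-G(u)$. By~\eqref{eq-G},
$H(pu)-H(u)=-\lambda\mu(Y)e(u)/(1-s)$. As $H$ is $\eta$-invariant, \eqref{propagate} shows
that
$$V(pu)-V(u)+\frac{\lambda}{1-s}\,e(u)Z(u)$$
is $q$-periodic. One more summation settles the case of $V$.\cqfd

\begin{Proposition}\label{prop-wild}
No tame sequence coincides, for infinitely many $M$, with
$$C_M=\sum_{n,k=1}^M\Omega(\alpha_k)E(\alpha_n,1/\alpha_k)
=\sum_{n,k=1}^M\Omega(\alpha_k)\big(\zeta(\alpha_n\alpha_k)+\zeta(p^{n-k}/\kappa^2)\big).$$
\end{Proposition}

\pf Let $(f_M)$ be tame, with associated sets $\Xi$ and $\mathcal B$. We may assume that
the functions $\Omega(\alpha_n)$ are linear combinations of $1$ and of the
functions~\eqref{symbols}. For large $M$, we shall find a pole of $C_M$ at which $f_M$ is
holomorphic.

Choose a real $z_1\in\cU$ at which the elements of $\Xi$ are holomorphic, $\rho'\ne0$, and
no monomial other than $1$ takes the value $1$. By~\eqref{indep}, only countably many
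points are excluded. Let $\varpi=2i\pi/\log q$, and write $\alpha_0=-q^{\theta}$, with
$\theta$ real on the real axis. By Rouch\'e's theorem, the equation
$$\theta(z)+M\rho(z)=\lfloor M\rho(z_1)\rfloor+\varpi(z)/2$$
has a solution $z_M=z_1+O(1/M)$. At this point
\begin{equation}\label{zM}
\alpha_M\in q^\zs\qquad\hbox{and}\qquad M\im\rho(z_M)=\tfrac12\im\varpi(z_1)+O(1/M).
\end{equation}

Let $b$ be a fixed monomial. Suppose that, for infinitely many $M$, we have
$p^jb\in q^\zs$ at $z_M$, for some $j=j(M)$ with $|j|\le2M$. Write $b=q^{\theta_b}$. Then
$j\rho+\theta_b\in\zs+\varpi\zs$ at $z_M$. Since $b(z_1)$ is real, $\im\theta_b(z_1)$ is a
multiple of $\frac12\im\varpi(z_1)$. Taking imaginary parts and using~\eqref{zM}, we find
that $j/M$ is within $O(1/M)$ of an integer. Along a subsequence, $j=iM+l$ with $i$ and $l$
fixed. By~\eqref{zM} again, $p^l\alpha_0^{-i}b\in q^\zs$ at $z_M$, and hence at $z_1$. By the
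choice of $z_1$,
\begin{equation}\label{rigid}
p^l\alpha_0^{-i}\,b\in q^\zs\qquad\hbox{identically.}
\end{equation}

We use this three times.
\begin{itemize}
\item[---] Take $b=\alpha_0/b'$ with $b'\in\mathcal B$, and $0\le j\le M$, so that
$i\in\{0,1\}$. For $i=1$, \eqref{rigid} contradicts the admissibility of $b'$. For $i=0$, it
says that $\alpha_j/b'\in q^\zs$, a case left out of~\eqref{symbols}. So for large $M$ all the
functions~\eqref{symbols} are holomorphic at $z_M$, and so are $f_M$ and the
$\Omega(\alpha_k)$ for $k\le M$.
\item[---] Take $b=\kappa^{-2}$. Then \eqref{rigid} contradicts~\eqref{indep}. So the terms
$\zeta(p^{n-k}/\kappa^2)$ are holomorphic at $z_M$.
\item[---] Take $b=1$ and $j\ne0$. Again \eqref{rigid} contradicts~\eqref{indep}. As
$\alpha_n\alpha_k=\alpha_M^2p^{n+k-2M}$, the terms $\zeta(\alpha_n\alpha_k)$ are holomorphic at
$z_M$ unless $n=k=M$.
\end{itemize}
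The remaining term of $C_M$ is $\Omega(\alpha_M)\zeta(\alpha_M^2)$. It has a pole at $z_M$,
because $\Omega(\alpha_M)=\Omega(1)\ne0$ at this point.\cqfd

\subsection{The series $\Gamma(z)$ is not D-algebraic}

\noindent{\bf Proof of Theorem~\ref{thm-main}.}
Let $\KK_L$ be the field of those elements of $\KK$ that can be continued meromorphically
along $\Lambda_L$ and come back unchanged. Define $\KK_R$ in the same way, and let
$\KK_0=\KK_L\cap\KK_R$. This differential field contains $\omega_1,\omega_2,\kappa,p^{1/2}$
and all the functions meromorphic in $|z|<1/2$. Let $\DD$ be the field of the elements of
$\KK$ that are D-algebraic over $\KK_0$. Assume that the theorem is false. A differential
equation satisfied by $\Gamma$ then holds for its continuations, so that
$\Gamma_M\in\DD$ in~\eqref{branches}.

We first list other elements of $\DD$. The integral of $dX/\sqrt\Delta$ between two
algebraic points satisfies the Picard--Fuchs equation with an algebraic right-hand
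side~\cite{manin}. Hence all monomials lie in $\DD$. So do $\chi$ and $r$, since $\chi$ and
$r\omega_1$ are algebraic. The heat equation for $\vartheta$ gives
$q\,\partial_q\zeta=\zeta_2/2+\zeta\zeta_1$. The Weierstrass equation expresses $\zeta_3$
as a polynomial in $\zeta_1$ whose coefficients depend on $q$ only, and so lie in $\KK_0$.
For a monomial $b\notin q^\zs$, the field $\DD(\zeta(b),\zeta_1(b),\zeta_2(b))$ is thus
stable under $d/dz$. Consequently $\zeta_j(b)\in\DD$ for all $j$.

In particular, $g_M-g_0\in\DD$ by Proposition~\ref{prop-tame}. The function $G(pu)-G(u)$
is a linear combination of $1$ and of functions $\zeta_j(u/b)$, with
$b\in w^{\pm1}p^\zs q^\zs$. The coefficients lie in $\KK_0$, because $G$ is meromorphic
above both good domains. Hence $G(\alpha_n)-G(\alpha_0)\in\DD$ for all $n$.

Next, Lemma~\ref{lem-loops} and Proposition~\ref{prop-G} show that $G(\alpha_0)$ is
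hypertranscendental over $\KK_R$, and that $G(u_1)$ is hypertranscendental over $\KK_L$. We
claim that
$$\lambda G(\alpha_0)\notin\DD+\DD g_0+\DD\lambda .$$
Otherwise, as $G(\alpha_0)\notin\DD$, we could solve for $\lambda$, and $G(u_1)$ would lie in
$\DD(g_0,G(\alpha_0))$. But $g_0$ and $G(\alpha_0)$ belong to $\KK_L$, since $\alpha_0$ is
holomorphic on $\cZ_L$. So $G(u_1)$ would be D-algebraic over $\KK_L$, which is false. The
claim provides a $\DD$-linear map $\phi:\KK\to\DD$ such that
$$\phi(1)=\phi(g_0)=\phi(\lambda)=0,\qquad \phi(\lambda G(\alpha_0))=1 .$$

The definition of $H$, combined with~\eqref{eq-G} and $\lambda G(u_1)=s^2(\lambda-1)$, gives
$$h_n\in-\frac{\chi}{1-s}\,\lambda G(\alpha_n)+\DD\lambda+\DD .$$
Hence $\phi(h_n)=-\chi/(1-s)$ for all $n$. Moreover, $\phi$ maps tame sequences to tame
sequences, because the functions~\eqref{symbols} lie in $\DD$.

We now apply $\phi$ to~\eqref{branches}. The left-hand side is sent to
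$\Gamma_M\,\phi(1+cg_M)=0$. By Proposition~\ref{prop-tame}, the right-hand side is sent to
$f_M-2r^2\chi^2C_M$, where $(f_M)$ is tame. As $r\chi\ne0$, the sequence $C_M$ agrees with a
tame sequence on all multiples of $N$. This contradicts
Proposition~\ref{prop-wild}.\cqfd

\noindent{\bf Remarks}\\
1. The points $\alpha_0$ and $u_1$ collide when $m(z)=0$, that is, at $z=(3-\sqrt5)/2$. This
is the reciprocal of Guba's bound~\cite{guba}. Our proof makes no use of the dominant
singularity of $\Gamma$: it rests on the three larger values $z_L$, $z_R$ and $z_*$.\\
2. The argument depends on the length formula for $\{x_0,x_1\}$. It says nothing about the
other finite generating sets of $F$.

\begin{thebibliography}{99}
\small
\bibitem{bb} J. M. Belk and K. S. Brown, Forest diagrams for elements of Thompson's group
$F$, \emph{Internat. J. Algebra Comput.} 15 (2005); arXiv:math/0305412.
\bibitem{benson} M. Benson, Growth series of finite extensions of $\zs^n$ are rational,
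\emph{Invent. Math.} 73 (1983).
\bibitem{bmp} M. Bousquet-M\'elou and M. Petkov\v sek, Walks confined in a quadrant are not
always D-finite, \emph{Theoret. Comput. Sci.} 307 (2003).
\bibitem{burillo} J. Burillo, Growth of positive words in Thompson's group $F$, \emph{Comm.
Algebra} 32 (2004).
\bibitem{bcw} J. Burillo, S. Cleary and B. Wiest, Computational explorations in Thompson's
group $F$, arXiv:math/0506346.
\bibitem{cannon} J. W. Cannon, The combinatorial structure of cocompact discrete hyperbolic
groups, \emph{Geom. Dedicata} 16 (1984).
\bibitem{cfp} J. W. Cannon, W. J. Floyd and W. R. Parry, Introductory notes on Richard
Thompson's groups, \emph{Enseign. Math.} 42 (1996).
\bibitem{dh} T. Dreyfus and C. Hardouin, Length derivative of the generating function of
walks confined in the quarter plane, \emph{Confluentes Math.} 13 (2021).
\bibitem{dhrs} T. Dreyfus, C. Hardouin, J. Roques and M. F. Singer, On the nature of the
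generating series of walks in the quarter plane, \emph{Invent. Math.} 213 (2018).
\bibitem{efr} M. Elder, \'E. Fusy and A. Rechnitzer, Counting elements and geodesics in
Thompson's group $F$, \emph{J. Algebra} 324 (2010); arXiv:0902.0202.
\bibitem{fim} G. Fayolle, R. Iasnogorodski and V. Malyshev, \emph{Random Walks in the
Quarter-Plane}, Springer, 1999.
\bibitem{fordham} S. B. Fordham, Minimal length elements of Thompson's group $F$,
\emph{Geom. Dedicata} 99 (2003).
\bibitem{guba} V. S. Guba, On the properties of the Cayley graph of Richard Thompson's group
$F$, \emph{Internat. J. Algebra Comput.} 14 (2004); arXiv:math/0211396.
\bibitem{hs} C. Hardouin and M. F. Singer, Differential Galois theory of linear difference
equations, \emph{Math. Ann.} 342 (2008).
\bibitem{kodaira} K. Kodaira, On compact analytic surfaces II, \emph{Ann. of Math.} 77
(1963).
\bibitem{kr} I. Kurkova and K. Raschel, On the functions counting walks with small steps in
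the quarter plane, \emph{Publ. Math. IH\'ES} 116 (2012).
\bibitem{manin} Yu. I. Manin, Rational points of algebraic curves over function fields,
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 27 (1963).
\bibitem{matucci} F. Matucci, \emph{Algorithms and classification in groups of
piecewise-linear homeomorphisms}, PhD thesis, 2008; arXiv:0807.2871.
\bibitem{parry} W. Parry, Growth series of some wreath products, \emph{Trans. Amer. Math.
Soc.} 331 (1992).
\bibitem{rains} E. M. Rains, Transformations of elliptic hypergeometric integrals,
\emph{Ann. of Math.} 171 (2010).
\bibitem{stoll} M. Stoll, Rational and transcendental growth series for the higher
Heisenberg groups, \emph{Invent. Math.} 126 (1996).
\end{thebibliography}

\end{document}
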